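\documentclass[letterpaper]{amsart}

\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[mathscr]{euscript}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bl}{\mathsf{b}}
\newcommand{\wh}{\mathsf{w}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Num}{\mathcal{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{A Short Proof of Universality for Lozenge Tiling Local Statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we give a short proof of Aggarwal's universality theorem for uniformly random lozenge tilings of general domains. The theorem states that, around any point of the liquid region, the tiling converges to the translation-invariant, extremal Gibbs measure whose slope is the gradient of the limit shape. Our proof uses no local law, elliptic regularity, or steepest descent. We cut the domain along a lattice line and show that the partition functions of the two halves respond in the same way to a local change on that line. This forces the inverse Kasteleyn matrix on the line to approach a discrete sine kernel, and a comparison of the three lattice directions identifies the limit.
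\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{Introduction}

\subsection{Preface}
\label{Preface}

The question of how the boundary of a domain influences a random tiling of it goes back to Kasteleyn \cite{Kas}. On the macroscopic scale it was answered by Cohn-Kenyon-Propp \cite{CKP}, whose variational principle states that the rescaled height function concentrates around a deterministic \emph{limit shape}. They also proposed an answer on the microscopic scale, as Conjecture 13.5 of \cite{CKP}. Near a point where the limit shape is not frozen, the tiling should be described by the translation-invariant, extremal Gibbs measure whose slope is that of the limit shape. These measures were classified by Sheffield \cite{She}, and their correlation functions are explicit determinants \cite{Ken97,KOS,OR}.

For lozenge tilings, the prediction was first verified on domains with additional structure, such as hexagons \cite{BKMM,Gor08} and domains built from trapezoids \cite{Gor17,Pet}. Laslier \cite{Las} showed that it is stable under bounded perturbations of the boundary height. The general case was established by Aggarwal \cite{Agg}. More recent works analyze the inverse Kasteleyn matrix on polygons \cite{Hua} and on astroidal zig-zag graphs \cite{BBG}, but to our knowledge \cite{Agg} has remained the only proof for general boundary data.

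Most of that proof is devoted to a \emph{local law}, stating that the height function is nearly linear on all mesoscopic scales. It is obtained by an induction on scales, from two effective forms of the variational principle and from regularity estimates for elliptic equations. The local law is then used to couple the tiling with non-intersecting Bernoulli walks, whose local statistics had been found by Gorin-Petrov \cite{GP} through steepest descent.

Here we prove the same theorem (Theorem \ref{main} below) by passing directly from the macroscopic scale to the microscopic one. The proof has three steps.

\begin{enumerate}
\item \emph{Ratio estimate}: Cut the domain along a horizontal line, and let $Z^+ (f)$ and $Z^- (f)$ be the suitably normalized numbers of tilings above and below it, given the heights $f$ on the line. We show that a local change of $f$ multiplies $Z^+$ and $Z^-$ by asymptotically the same factor. This factor depends on $f$ at every scale. However, we never need to know its size, and this is why no local law is required.

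\item \emph{Kernel estimates}: We deduce that the inverse Kasteleyn matrix is asymptotically symmetric along each lattice line, and that certain $2 \times 2$ minors of it involving two parallel lines are bounded, however far apart these lines are.

\item \emph{Identification}: A short Fourier argument shows that any limit with these two properties is a discrete sine kernel along each line. At a vertex, the kernels in the three lattice directions must be compatible, and the compatibility condition is the law of sines. Its only solutions are the predicted slope and three frozen ones, and the latter are excluded by a continuity argument.
\end{enumerate}

The results we use without proof are the variational principle (Proposition \ref{global}), the determinantal formulas \eqref{gibbs} and \eqref{kenyon}, and the inequalities of Holley and Azuma-Hoeffding. Since we argue by compactness, we obtain no rate of convergence, and we do not recover the quantitative local law of \cite{Agg}.

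Several ideas below come from earlier work. The first step uses an idea from Sections 3 and 4 of \cite{Agg}, namely, to enclose the tiling between two ensembles of non-intersecting walks, which have slightly different drifts and start from perturbations of a row of the tiling. We make this comparison on a nearly macroscopic region, and extract from it only a ratio of partition functions. Our walks are the known cyclic version (see \cite{BT,MOW}) of those of K\"onig-O'Connell-Roch \cite{KOR}. The comparison is made by cluster swapping, as in \cite{She}, and the concentration bound for the walks follows Cohn-Elkies-Propp \cite{CEP}. In the second step, the coupling by exchange of double-dimer loops is the one used in Section 3 of \cite{Las}, and the Cauchy-Schwarz inequality is applied in the spirit of reflection positivity \cite{FILS}. The Fourier argument in the third step is modeled on the description of free-fermion ground states as Fermi seas (see \cite{AM}).

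\subsection{Lozenge Tilings and Height Functions}
\label{Tilings}

Set $e_1 = (1, 0)$, $e_2 = (0, 1)$, and $e_3 = (-1, -1)$. The \emph{triangular lattice} $\mathbb{T}$ has vertex set $\Z^2$ and edges $[u, u + e_i]$; such an edge has \emph{type $i$}. Let $\bl (x, y)$ and $\wh (x, y)$ denote the triangular faces directly above and below the edge from $(x, y)$ to $(x + 1, y)$. We call them \emph{black} and \emph{white}, respectively. The neighbors of $\bl (x, y)$ across its edges of types $1$, $2$, and $3$ are $\wh (x, y)$, $\wh (x + 1, y + 1)$, and $\wh (x, y + 1)$.

A \emph{lozenge} is a pair of faces with a common edge, which it is said to \emph{cover}. A \emph{tiling} of a set of faces is a partition of it into lozenges, that is, a perfect matching of its dual graph. A \emph{domain} is a finite, simply-connected union of faces.

A \emph{height function} on a domain is an integer-valued function $H$ on its vertices whose increments in the directions $e_1$, $e_2$, and $-e_3$ belong to $\{ 0, 1 \}$. Declare the edge $[u, u + e_i]$ to be covered if $H (u + e_i) - H (u)$ takes the larger of its two possible values. Then each face has exactly one covered edge. Conversely, any set of edges with this property comes from a height function, unique up to an additive constant. In particular, the tilings of a tileable domain correspond to the height functions with a certain restriction to its boundary, called the \emph{boundary height function} of the domain. The pointwise maximum and minimum of two height functions are again height functions.

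\subsection{Infinite-Volume Gibbs Measures}
\label{Measures}

Let $\mathcal{T} = \{ (s, t) \in \R_{> 0}^2 : s + t < 1 \}$. Given $(s, t) \in \mathcal{T}$, we write
\begin{equation*}
(p_1, p_2, p_3) = (s, t, 1 - s - t); \qquad a_i = \sin (\pi p_i); \qquad \gamma = \frac{a_2}{a_3}.
\end{equation*}
Thus the $a_i$ are the side lengths of a triangle with angles $\pi p_i$. Define the \emph{Kasteleyn matrix} by setting $A (\wh, \bl) = a_i$ if the faces $\wh$ and $\bl$ share an edge of type $i$, and $A (\wh, \bl) = 0$ if they share no edge. Inverting $A$ by the Fourier transform gives
\begin{equation}
\label{cst}
C_{s, t} \big( \bl (x, y), \wh (x', y') \big) = \frac{1}{4 \pi^2} \int_0^{2 \pi} \int_0^{2 \pi} \frac{e^{\ii (x - x') \theta + \ii (y - y') \phi}}{a_1 + (a_2 e^{-\ii \theta} + a_3) e^{-\ii \phi}} \, d \theta \, d \phi.
\end{equation}

Let $\mu_{s, t}$ denote the translation-invariant, extremal Gibbs measure of slope $(s, t)$ on tilings of $\mathbb{T}$. We will only use its explicit description \cite{Ken09,KOS}, which states that it gives any distinct lozenges $\bl_1 \wh_1, \ldots, \bl_k \wh_k$ the joint probability
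\begin{equation}
\label{gibbs}
\prod_{j = 1}^k A (\wh_j, \bl_j) \cdot \det \big[ C_{s, t} (\bl_i, \wh_j) \big]_{1 \le i, j \le k}.
\end{equation}

For $q \in [0, 1]$, define the \emph{discrete sine kernel}
\begin{equation}
\label{sine}
\Pi_q (x, x') = \frac{1}{2 \pi} \int_{\pi - \pi q}^{\pi + \pi q} e^{\ii (x - x') \theta} d \theta, \quad \text{so that} \quad \Pi_q (x, x) = q, \quad \Pi_q (x, x \pm 1) = - \frac{\sin (\pi q)}{\pi}.
\end{equation}
By the law of cosines, $|a_2 e^{-\ii \theta} + a_3| < a_1$ holds for $\theta \in [0, 2 \pi]$ exactly when $|\theta - \pi| < \pi s$. Integrating over $\phi$ in \eqref{cst} therefore gives
\begin{equation}
\label{cstline}
a_1 C_{s, t} \big( \bl (x, y), \wh (x', y) \big) = \Pi_s (x, x').
\end{equation}

\subsection{Results}
\label{Results}

Let $\mathfrak{R} \subset \R^2$ be a bounded, simply-connected open set whose boundary is a piecewise smooth, simple curve. A Lipschitz function on $\overline{\mathfrak{R}}$ is \emph{admissible} if its gradient lies in $\overline{\mathcal{T}}$ almost everywhere. Let $\mathfrak{h} : \partial \mathfrak{R} \to \R$ have an admissible extension. The \emph{limit shape} $\mathcal{H}$ of $(\mathfrak{R}, \mathfrak{h})$ is the unique \cite{CKP,DS} admissible extension that maximizes $\int_{\mathfrak{R}} \sigma (\nabla \mathcal{H})$, where
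\begin{equation*}
\sigma (s, t) = - \frac{1}{\pi} \sum_{i = 1}^3 \int_0^{\pi p_i} \log |2 \sin z| \, dz.
\end{equation*}

We use the notion of convergence of domains from \cite{Agg}. Given $\mathfrak{R}_N \subset \R^2$, call a point of $\overline{\mathfrak{R}}$ and a point of $\overline{\mathfrak{R}}_N$ \emph{$\delta$-close} if they can be joined to a common point of $\mathfrak{R} \cap \mathfrak{R}_N$ by paths of length less than $\delta$, through $\mathfrak{R}$ and through $\mathfrak{R}_N$, respectively. Given also $\mathfrak{h}_N : \partial \mathfrak{R}_N \to \R$, we say that $(\mathfrak{R}_N, \mathfrak{h}_N)$ \emph{converges} to $(\mathfrak{R}, \mathfrak{h})$ if the following holds for each $\delta > 0$ and all large $N$. Every point of either set is $\delta$-close to a point of the other, and every boundary point of either set is $\delta$-close to a boundary point of the other, at which the boundary value differs by less than $\delta$.

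The following result is Theorem 1.5 of \cite{Agg}.

\begin{thm}
\label{main}
Let $(\mathfrak{R}, \mathfrak{h})$ and $\mathcal{H}$ be as above, and let $\mathfrak{v} \in \mathfrak{R}$ be a point at which $\mathcal{H}$ has derivative $\nabla \mathcal{H} (\mathfrak{v}) = (s, t) \in \mathcal{T}$. Let $R_1, R_2, \ldots$ be tileable domains with boundary height functions $h_1, h_2, \ldots$, such that $\big( N^{-1} R_N, N^{-1} h_N (N \, \cdot) \big)$ converges to $(\mathfrak{R}, \mathfrak{h})$. Let $v_N$ be a vertex of $R_N$ with $N^{-1} v_N \to \mathfrak{v}$. Then a uniformly random tiling of $R_N$, translated by $-v_N$, converges locally in distribution to $\mu_{s, t}$.
\end{thm}

Here, local convergence means that the joint probability of any fixed, finite set of lozenges converges. We will deduce Theorem \ref{main} from a statement that does not mention limit shapes. The \emph{hexagon} of radius $n$ and center $c \in \Z^2$ is the set $c + \big\{ (x, y) : \max \{ |x|, |y|, |x - y| \} \le n \big\}$. For a height function $H$, we set $\overline{H} (x, y) = H (x, y) - sx - ty$.

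\begin{definition}
\label{flat}
Consider a sequence of hexagons $\Lambda$, with radii $n \to \infty$ and with centers at distance $o (n)$ from the origin. On each of them, let $H$ be a uniformly random height function with prescribed boundary values $h : \partial \Lambda \cap \Z^2 \to \Z$. We call this a \emph{flat sequence of slope $(s, t)$} if $n^{-1} \max_{\Lambda} |\overline{H}|$ tends to $0$ in probability.
\end{definition}

\begin{thm}
\label{flatlimit}
Along any flat sequence of slope $(s, t) \in \mathcal{T}$, the tiling associated with $H$ converges locally in distribution to $\mu_{s, t}$.
\end{thm}

\subsection{Outline}
\label{Outline}

In Section \ref{Preliminaries} we reduce Theorem \ref{main} to Theorem \ref{flatlimit} and recall some facts about Kasteleyn matrices. We then carry out the three steps of Section \ref{Preface}, beginning with the last. In Section \ref{Convergence} we state the kernel estimates (Proposition \ref{kernel}) and deduce Theorem \ref{flatlimit} from them. In Section \ref{KernelEstimates} we derive the kernel estimates from the ratio estimate (Proposition \ref{ratio}), which is proved in Section \ref{RatioEstimate}.

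Implicit constants may depend on $(s, t)$ and on any lattice points that have been fixed. When we write $X = (1 + o(1)) Y$ for nonnegative quantities, we allow both of them to vanish.

\section{Miscellaneous Preliminaries}
\label{Preliminaries}

In this section we recall the global law and use it to reduce Theorem \ref{main} to Theorem \ref{flatlimit}. We then describe the symmetries of flat sequences and their Kasteleyn matrices.

\subsection{The Global Law}
\label{GlobalLaw}

The following is the variational principle for lozenge tilings.\footnote{It is often stated for domains that approximate $\mathfrak{R}$ from the inside. The general case follows by conditioning on the tiling in a boundary layer of width $o(N)$, where the Lipschitz property determines the height up to $o(N)$.}

\begin{prop}[{\cite[Theorem 1.1]{CKP}, \cite[Theorem 9]{Ken09}}]
\label{global}
In the setting of Theorem \ref{main}, let $H_N$ be the height function of a uniformly random tiling of $R_N$. Then the maximum of $\big| N^{-1} H_N (v) - \mathcal{H} (N^{-1} v) \big|$ over the vertices $v$ of $R_N \cap N \mathfrak{R}$ tends to $0$ in probability.
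\end{prop}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{flatlimit}]
Choose $\varpi = \varpi_N \to 0$, with $\varpi \ge N^{-1}$ and $\varpi \ge |N^{-1} v_N - \mathfrak{v}|$, such that the maximum in Proposition \ref{global} exceeds $\varpi$ with probability at most $\varpi$. Set $n = \lceil \varpi^{1/2} N \rceil$, so that $n \to \infty$, $n = o (N)$, and $\varpi N = o (n)$. Let $\Lambda$ be the hexagon of radius $n$ centered at $v_N$. For large $N$, a small fixed disk around $\mathfrak{v}$ meets $N^{-1} R_N$ but not its boundary, so $\Lambda \subset R_N \cap N \mathfrak{R}$. Since $\mathcal{H}$ is differentiable at $\mathfrak{v}$, we have
\begin{equation*}
N \mathcal{H} (N^{-1} v) = N \mathcal{H} (\mathfrak{v}) + (s, t) \cdot (v - v_N) + o (n), \qquad \text{uniformly for $v \in \Lambda$}.
\end{equation*}
Translate $v_N$ to the origin and set $H = H_N - \lfloor N \mathcal{H} (\mathfrak{v}) \rfloor$. Then there is a deterministic $\omega = o (n)$ such that the event $E = \{ \max_{\Lambda} |\overline{H}| > \omega \}$ has probability at most $\varpi$.

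Call a value $h$ of $H |_{\partial \Lambda}$ typical if $\PP [E \mid h] \le \varpi^{1/2}$. By Markov's inequality, $H |_{\partial \Lambda}$ is typical with probability at least $1 - \varpi^{1/2}$. Given $h$, the restriction $H |_{\Lambda}$ is uniform among the height functions with these boundary values. Hence any choice of one typical $h$ for each $N$ defines a flat sequence. By Theorem \ref{flatlimit}, the conditional probability of a fixed set of lozenges therefore converges to \eqref{gibbs}, uniformly over typical $h$. Averaging over $h$ gives the theorem.
\end{proof}

\subsection{Symmetries}
\label{Symmetries}

From now on we work with a flat sequence of slope $(s, t) \in \mathcal{T}$. Since $h$ is deterministic and $H$ is Lipschitz, Definition \ref{flat} implies that
\begin{equation}
\label{mean}
\max_{\partial \Lambda} |\overline{h}| = o (n); \qquad \EE \Big[ \max_{\Lambda} |\overline{H}| \Big] = o (n).
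\end{equation}

Flatness is preserved by passing to a subsequence, and by translating by lattice vectors of length $o(n)$. Moreover, $\overline{H} (u + e_i) - \overline{H} (u)$ equals $1 - p_i$ if the edge $[u, u + e_i]$ is covered, and $-p_i$ otherwise. So a linear map that permutes $e_1, e_2, e_3$ transports $\overline{H}$ to the corresponding function for another flat sequence, with the $p_i$ permuted. We use two such maps.

The \emph{reflection} $(x, y) \mapsto (x - y, -y)$ exchanges $e_2$ and $e_3$. It fixes the line $\{ y = 0 \}$ and the heights on it, exchanges the two sides of this line, preserves $s$, and replaces $\gamma$ with $\gamma^{-1}$.

The \emph{rotation} $(x, y) \mapsto (-y, x - y)$ permutes the $e_i$ cyclically and preserves the colors of faces. It carries $A$, and hence its Fourier inverse \eqref{cst}, to the corresponding matrices for the permuted slope. Thus a statement proved for the line $\{ y = 0 \}$ and all flat sequences applies to every lattice line of type $i$, with $(p_1, a_1)$ replaced by $(p_i, a_i)$. The same holds for \eqref{cstline}.

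\subsection{The Inverse Kasteleyn Matrix}
\label{Kasteleyn}

The function $h$ determines which edges of $\partial \Lambda$ are covered. Let $D$ be the set of faces of $\Lambda$ that contain none of these edges. Then $H$ corresponds to a uniformly random tiling of $D$. Let $\Num$ be the number of tilings of $D$, and let $\Num_S$ be the number of tilings of $D \setminus S$, for any $S \subset D$.

Every bounded face of the dual graph of $D$ is a hexagon. So, by Kasteleyn's theorem, all tilings of $D$ have the same sign when viewed as bijections from white faces to black ones (see Lectures 2 and 3 of \cite{Gor21}). We order the faces so that this sign is positive. The restriction of $A$ to $D$ is thus invertible, and we denote its inverse by $C_n$. By \cite{Ken97}, distinct lozenges $\bl_1 \wh_1, \ldots, \bl_k \wh_k$ in $D$ have joint probability
\begin{equation}
\label{kenyon}
\prod_{j = 1}^k A (\wh_j, \bl_j) \cdot \det \big[ C_n (\bl_i, \wh_j) \big]_{1 \le i, j \le k}.
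\end{equation}
We abbreviate $K_n (x, y; x', y') = a_1 C_n \big( \bl (x, y), \wh (x', y') \big)$.

Assign the factor $\gamma^x (a_3 / a_1)^y$ to $\wh (x, y)$, and the factor $a_1 \gamma^{-x} (a_3 / a_1)^{-y}$ to $\bl (x, y)$. The weight $A (\wh, \bl)$ of a lozenge is the product of the factors of its two faces. Hence all tilings of a given set of faces have the same weight, and removing the pair $\bl (x, y), \wh (x', y)$ multiplies this weight by $a_1^{-1} \gamma^{x - x'}$. Cramer's rule now gives, for $\bl = \bl (x, 0)$ and $\wh = \wh (x', 0)$,
\begin{equation}
\label{cramer}
K_n (x, 0; x', 0) = \frac{\gamma^{x - x'}}{\Num} \sum_{\M} \sgn \big( \M \cup \{ \bl \wh \} \big),
\end{equation}
where $\M$ ranges over the tilings of $D \setminus \{ \bl, \wh \}$, and $\M \cup \{ \bl \wh \}$ is the bijection that extends $\M$ by matching $\wh$ with $\bl$. Similarly, if $S$ consists of distinct faces $\bl (x_j, y_j)$ and $\wh (x_j', y_j)$ for $1 \le j \le k$, then Jacobi's formula for the minors of an inverse gives
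\begin{equation}
\label{jacobi}
\Big| \det \big[ K_n (x_i, y_i; x_j', y_j) \big]_{1 \le i, j \le k} \Big| \le \frac{\Num_S}{\Num} \prod_{j = 1}^k \gamma^{x_j - x_j'}.
\end{equation}

\section{Convergence of Local Statistics}
\label{Convergence}

In this section we prove Theorem \ref{flatlimit}, assuming the following proposition, whose proof is given in Section \ref{KernelEstimates}.

\begin{prop}
\label{kernel}
Along any flat sequence, we have for fixed $x, x' \in \Z$ that
\begin{equation}
\label{oneline}
\big| K_n (x, 0; x', 0) \big| \le 1 + o (1); \qquad K_n (x, 0; x', 0) = K_n (x', 0; x, 0) + o (1).
\end{equation}
Moreover, for fixed integers $x_1, x_1', x_2, x_2'$ and $0 = y_1 < y_2$, we have
\begin{equation}
\label{twolines}
\Big| \det \big[ K_n (x_i, y_i; x_j', y_j) \big]_{1 \le i, j \le 2} \Big| \le 1 + o (1).
\end{equation}
\end{prop}

\subsection{Limit Points of the Inverse Kasteleyn Matrix}
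\label{LimitPoints}

For a function $C (\bl, \wh)$, let $K_{y, y'}$ denote the $\Z \times \Z$ matrix whose $(x, x')$ entry is $a_1 C \big( \bl (x, y), \wh (x', y') \big)$. Define the convolution operator $B$ by
\begin{equation*}
(B \varphi) (x) = - a_1^{-1} \big( a_2 \varphi (x - 1) + a_3 \varphi (x) \big).
\end{equation*}
By the list of neighbors in Section \ref{Tilings}, the equations $AC = I$ and $CA = I$ read
\begin{equation}
\label{recursion}
K_{y, y'} = B K_{y - 1, y'} + \mathbf{1}_{y = y'} I; \qquad K_{y, y'} = K_{y, y' + 1} B + \mathbf{1}_{y = y'} I.
\end{equation}
They hold for $C_{s, t}$, and any fixed entry of them holds for $C_n$ once $n$ is large. Call a pair $(\bl, \wh)$ \emph{aligned} if some lattice line contains both an edge of $\bl$ and an edge of $\wh$.

\begin{lem}
\label{aligned}
For each pair $(\bl, \wh)$, finitely many entries of the equation $AC = I$ express $C (\bl, \wh)$ as a linear combination of values of $C$ at aligned pairs, with coefficients independent of $C$.
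\end{lem}

\begin{proof}
The triangle $\wh$ is an intersection of three half-planes, so one of the three lines through its edges separates it from $\bl$. After a rotation, this line is horizontal. Then $\wh = \wh (x', y')$ and $\bl = \bl (x, y)$ with $y \ge y'$, and \eqref{recursion} gives $K_{y, y'} = B^{y - y'} K_{y', y'}$.
\end{proof}

By \eqref{oneline} and Section \ref{Symmetries}, the sequence $C_n (\bl, \wh)$ is bounded for each aligned pair. By Lemma \ref{aligned}, it is bounded for every pair. So each subsequence has a further subsequence along which $C_n$ converges pointwise. We call any such limit a \emph{limit point}; it satisfies \eqref{recursion}.

\subsection{The Kernel on a Line}
\label{LineKernel}

We first determine a limit point on a single line, up to one parameter.

\begin{lem}
\label{line}
For any limit point $C$, there exists $q \in [0, 1]$ such that $K_{0, 0} = \Pi_q$.
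\end{lem}

\begin{proof}
Set $P = K_{0, 0}$, which is real and symmetric by \eqref{oneline}. By \eqref{kenyon}, each principal minor of $P$ is a limit of probabilities that given edges are all covered. By inclusion-exclusion, each principal minor of $I - P$ is a limit of probabilities that none of them is covered. All of these minors are therefore nonnegative, so $P$ is an operator on $\ell^2 (\Z)$ with $0 \le P \le I$. We may assume that $P \ne 0$, since $\Pi_0 = 0$.

For $y \ge 1$, set $U_y = K_{y, 0}$ and $V_y = K_{0, y}$. By \eqref{recursion},
\begin{equation}
\label{uv}
U_y = B^y P; \qquad V_y B^y = P - I.
\end{equation}
The entries of $K_{0, 0}$ and $K_{y, y}$ have modulus at most $1$. So, by \eqref{twolines}, the product of any entry of $U_y$ with any entry of $V_y$ has modulus at most $2$. The operator $B$ is the Fourier multiplier with symbol $- a_1^{-1} (a_2 e^{-\ii \theta} + a_3)$, whose modulus is a strictly decreasing function of $|\theta| \in [0, \pi]$. In particular, $B$ is injective on $\ell^2 (\Z)$. Hence $U_y \ne 0$, and the entries of $V_y$ are bounded, as are those of $U_y$.

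Fix $\theta_0 \in (0, \pi)$. Call a sequence \emph{low} or \emph{high} if its Fourier transform is smooth on the circle and has support in $\{ |\theta| < \theta_0 \}$ or in $\{ \theta_0 < |\theta| \le \pi \}$, respectively. Let $\varphi$ be low and $\psi$ be high. Let $\varphi_y$ be the low sequence with $(B^{\mathsf{T}})^y \varphi_y = \varphi$, and set $\psi_y = B^y \psi$. By \eqref{uv} and the symmetry of $P$, we have $P \varphi = U_y^{\mathsf{T}} \varphi_y$ and $(P - I) \psi = V_y \psi_y$, where all sums converge absolutely. Thus
\begin{equation}
\label{product}
\| P \varphi \|_{\infty} \, \| (P - I) \psi \|_{\infty} \le 2 \| \varphi_y \|_1 \| \psi_y \|_1.
\end{equation}
There are $\alpha_1 > \alpha_2 > 0$ such that the modulus of the symbol is at least $\alpha_1$ on the support of $\widehat{\varphi}$ and at most $\alpha_2$ on the support of $\widehat{\psi}$. The $\ell^1$ norm of a sequence is at most a constant times the $\mathcal{C}^2$ norm of its Fourier transform. So the right side of \eqref{product} is $O \big( y^4 (\alpha_2 / \alpha_1)^y \big)$, and letting $y \to \infty$ shows that the left side vanishes.

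Therefore, for each $\theta_0$, either $P$ annihilates all low sequences or it fixes all high ones. Let $\theta_*$ be the supremum of the $\theta_0$ for which the former holds, with $\theta_* = 0$ if there is none. By density, $P$ annihilates the sequences in $\ell^2 (\Z)$ with frequencies in $[-\theta_*, \theta_*]$, and it fixes their orthogonal complement. This says that $P = \Pi_q$ for $q = 1 - \theta_* / \pi$.
\end{proof}

Next we compare the three lattice directions.

\begin{lem}
\label{slope}
Let $C$ be a limit point. Then there exists $q_1 \in \{ 0, s, 1 \}$ such that $K_{y, y} = \Pi_{q_1}$ for all $y$. If $q_1 = s$, then $C = C_{s, t}$.
\end{lem}

\begin{proof}
By Lemma \ref{line} and Section \ref{Symmetries}, the restriction of $a_i C$ to the faces along any line of type $i$ is a kernel $\Pi_q$. By \eqref{kenyon}, $q$ is the limiting probability that any given edge of this line is covered. For each $r$, the numbers of covered edges in $[0, r] \times \{ y \}$ and in $[0, r] \times \{ y + 1 \}$ differ by at most $1$, because vertical increments of $H$ lie in $\{ 0, 1 \}$. Letting $r \to \infty$, we see that all horizontal lines have the same parameter $q_1$. Likewise, all lines of type $i$ have the same parameter $q_i$. Since each face has exactly one covered edge, $q_1 + q_2 + q_3 = 1$.

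The faces $\bl (-1, 0)$ and $\wh (0, 0)$ lie along consecutive edges of the line $\{ y = 0 \}$, and also along consecutive edges of $\{ x = 0 \}$. The same is true of $\bl (0, 0)$ and $\wh (-1, 0)$, for the lines $\{ y = 0 \}$ and $\{ y = x \}$. Evaluating $C$ at each of these pairs in two ways using \eqref{sine}, we obtain
\begin{equation*}
\frac{\sin (\pi q_1)}{a_1} = \frac{\sin (\pi q_2)}{a_2} = \frac{\sin (\pi q_3)}{a_3}.
\end{equation*}
If this common value is $0$, then $q_1 \in \{ 0, 1 \}$. Otherwise, by the law of sines, the triangle with angles $\pi q_i$ has sides proportional to the $a_i$, and so $q_i = p_i$ for each $i$. In the latter case, $C$ agrees with $C_{s, t}$ at all aligned pairs by \eqref{cstline}, and hence everywhere by Lemma \ref{aligned}.
\end{proof}

\subsection{Proof of Theorem \ref{flatlimit}}
\label{ProofFlat}

It remains to exclude the two frozen values of $q_1$.

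\begin{proof}[Proof of Theorem \ref{flatlimit}]
Set $d_n (x) = \EE \big[ H (x + 1, 0) - H (x, 0) \big] = K_n (x, 0; x, 0)$. By \eqref{mean}, there are integers $r_n \to \infty$ with $r_n = o (n)$ and $\EE \big[ \max_{\Lambda} |\overline{H}| \big] = o (r_n)$. Then
\begin{equation}
\label{average}
\frac{1}{r_n} \sum_{x = 0}^{r_n - 1} d_n (x) = \frac{\EE \big[ H (r_n, 0) - H (0, 0) \big]}{r_n} = s + o (1).
\end{equation}

Choose any integers $x_n \in [0, r_n]$, and apply Lemma \ref{slope} to the flat sequence translated by $-(x_n, 0)$. It shows that each subsequence has a further one along which $d_n (x_n)$ and $d_n (x_n + 1)$ converge to the same element of $\{ 0, s, 1 \}$. As the $x_n$ were arbitrary,
\begin{equation*}
\max_{0 \le x \le r_n} \dist \big( d_n (x), \{ 0, s, 1 \} \big) = o (1); \qquad \max_{0 \le x \le r_n} \big| d_n (x + 1) - d_n (x) \big| = o (1).
\end{equation*}
So, for large $n$, the element of $\{ 0, s, 1 \}$ nearest to $d_n (x)$ is the same for all $x \in [0, r_n]$. By \eqref{average} this element is $s$, and therefore $d_n (0) \to s$. Lemma \ref{slope} now shows that $C_{s, t}$ is the only limit point. Hence $C_n \to C_{s, t}$ pointwise, and \eqref{kenyon} converges to \eqref{gibbs}.
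\end{proof}

\section{Estimates for the Inverse Kasteleyn Matrix}
\label{KernelEstimates}

In this section we prove Proposition \ref{kernel}. We state the ratio estimate in Section \ref{Rows}, check in Section \ref{Removed} that it applies to most of the tilings counted in \eqref{cramer} and \eqref{jacobi}, and conclude in Section \ref{ProofKernel}.

\subsection{Rows and Their Partition Functions}
\label{Rows}

Let $J = \{ x \in \Z : (x, 0) \in \Lambda \}$, whose endpoints are $\pm n + o (n)$. A \emph{row} is a function $f : J \to \Z$ with increments in $\{ 0, 1 \}$ that agrees with $h (\cdot, 0)$ at both endpoints. We call $x$ a \emph{hole} of $f$ if $f (x + 1) = f (x) + 1$, and a \emph{particle} if $f (x + 1) = f (x)$. A row is determined by its set of holes, and we identify the two.

Set $\Lambda^{\pm} = \Lambda \cap \{ \pm y \ge 0 \}$. Let $\Num^{\pm} (f)$ be the number of height functions on $\Lambda^{\pm}$ that equal $h$ on $\partial \Lambda$ and $f$ on $\{ y = 0 \}$. Writing $|f| = \sum_{x \in J} f (x)$, define
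\begin{equation*}
Z^{\pm} (f) = \gamma^{\mp |f|} \Num^{\pm} (f); \qquad \PP [f] = \frac{\Num^- (f) \Num^+ (f)}{\Num} = \frac{Z^- (f) Z^+ (f)}{\Num}.
\end{equation*}
Thus $\PP [f]$ is the probability that $H (\cdot, 0) = f$.

Fix $\omega = \omega_n \to \infty$ with $\omega = o (n)$, such that $\max_{\Lambda} |\overline{H}| \le \omega$ with probability $1 - o (1)$. Call a row $f$ \emph{flat} if $|f (x) - sx| \le 2 \omega$ for all $x \in J$. This places no restriction on the arrangement of holes at scales below $\omega$. The next proposition is proved in Section \ref{RatioEstimate}.

\begin{prop}
\label{ratio}
There are positive functions $\Delta = \Delta_n$ on the flat rows with the following property. For fixed $r$, uniformly over flat rows $f, f'$ that agree outside of $[-r, r]$, we have
\begin{equation}
\label{ratioidentity}
\frac{Z^+ (f')}{\Delta (f')} = \big( 1 + o (1) \big) \frac{Z^+ (f)}{\Delta (f)}; \qquad \frac{Z^- (f')}{\Delta (f')} = \big( 1 + o (1) \big) \frac{Z^- (f)}{\Delta (f)}.
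\end{equation}
\end{prop}

By translation, these definitions and Proposition \ref{ratio} apply on any fixed horizontal line.

\subsection{Tilings With Faces Removed}
\label{Removed}

Fix $k \in \{ 1, 2 \}$ and integers $x_j, x_j', y_j$ for $1 \le j \le k$, where $y_1 = 0$, and $y_2 > 0$ if $k = 2$. Let $S$ consist of the faces $\bl (x_j, y_j)$ and $\wh (x_j', y_j)$. For a tiling $\M$ of $D \setminus S$, let $Y_j$ be the set of $x$ such that $\M$ contains the lozenge $\bl (x, y_j) \wh (x, y_j)$. It contains neither $x_j$ nor $x_j'$. We write $Y + x$ for $Y \cup \{ x \}$.

The lines $\{ y = y_j \}$ cut $\Lambda$ into $k + 1$ pieces. Within each piece, regard the horizontal edge of a removed face as covered. Then $\M$ corresponds to a height function on each piece, equal to $h$ on $\partial \Lambda$. The row on $\{ y = y_j \}$ is $Y_j + x_j'$ for the piece below this line, and $Y_j + x_j$ for the piece above it. Conversely, any such height functions define a tiling of $D \setminus S$. Call $\M$ \emph{flat} if all $2k$ of these rows are flat.

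\begin{lem}
\label{mostflat}
The number of flat tilings of $D \setminus S$ is $\big( 1 - o (1) \big) \Num_S$.
\end{lem}

\begin{proof}
Assume that $\Num_S > 0$, and superimpose independent, uniformly random tilings $\M_0$ of $D$ and $\M_1$ of $D \setminus S$. In the dual graph, their union consists of doubled edges, cycles, and $k$ simple paths with endpoints in $S$. Exchanging the two tilings along all of the cycles is an involution on pairs. The resulting tiling $\M$ of $D \setminus S$ is therefore uniform, and it differs from $\M_0$ only along the paths.

Direct the dual edges of $\M$ from white to black, and those of $\M_0$ from black to white; this orients the paths. The numbers of edges that $\M$ and $\M_0$ cover in a horizontal segment differ by the signed number of times that the paths cross it. We claim that this number is $O (1)$. Indeed, close each path by adding a directed dual path of bounded length. The resulting closed walk decomposes into simple cycles. Each of them uses an added edge, so there are $O(1)$ of them, and each has signed crossing number $-1$, $0$, or $1$ with the segment.

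Hence the rows of $\M$ are uniformly within $O (1)$ of the corresponding rows of $\M_0$. With probability $1 - o (1)$, the latter are within $\omega + O (1)$ of the function $sx$. Since $\omega \to \infty$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{kernel}}
\label{ProofKernel}

Fix a horizontal line and integers $x, x'$. Call a set $Y$ \emph{good} if it contains neither $x$ nor $x'$, and if $Y + x$ and $Y + x'$ are flat rows. Since $|Y + x'| - |Y + x| = x - x'$ (where $|\cdot|$ is the sum of the heights), Proposition \ref{ratio} gives, uniformly over good $Y$,
\begin{align}
\label{lower}
\gamma^{x - x'} \Num^- (Y + x') & = \big( 1 + o (1) \big) \frac{\Delta (Y + x')}{\Delta (Y + x)} \, \Num^- (Y + x); \\
\label{upper}
\gamma^{x - x'} \Num^+ (Y + x) & = \big( 1 + o (1) \big) \frac{\Delta (Y + x)}{\Delta (Y + x')} \, \Num^+ (Y + x'); \\
\label{both}
\PP [Y + x'] & = \big( 1 + o (1) \big) \frac{\Delta (Y + x')^2}{\Delta (Y + x)^2} \, \PP [Y + x].
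\end{align}
For the line at height $y$, define a random variable $\rho_y (x, x')$ as follows. It equals $\Delta (Y + x') / \Delta (Y + x)$ if the row of $H$ on this line is $Y + x$ for some good $Y$, and it equals $0$ otherwise. By \eqref{both},
\begin{equation}
\label{moment}
\EE \big[ \rho_y (x, x')^2 \big] = \big( 1 + o (1) \big) \sum_{Y \text{ good}} \PP [Y + x'] \le 1 + o (1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{kernel}]
We begin with \eqref{twolines}. Let $\Num^{\circ} (f_1, f_2)$ count the height functions on the piece of $\Lambda$ between $\{ y = 0 \}$ and $\{ y = y_2 \}$ that equal $h$ on $\partial \Lambda$ and have rows $f_1$ and $f_2$ on these lines. By Lemma \ref{mostflat}, the right side of \eqref{jacobi} for $k = 2$ equals
\begin{equation*}
\frac{1 + o (1)}{\Num} \sum_{Y_1, Y_2 \text{ good}} \gamma^{x_1 - x_1'} \Num^- (Y_1 + x_1') \cdot \Num^{\circ} (Y_1 + x_1, Y_2 + x_2') \cdot \gamma^{x_2 - x_2'} \Num^+ (Y_2 + x_2),
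\end{equation*}
where $\Num^-$ refers to the lower line and $\Num^+$ to the upper one. Apply \eqref{lower} to the first factor and \eqref{upper} to the last. The probability that $H$ has rows $f_1$ and $f_2$ on the two lines is $\Num^- (f_1) \Num^{\circ} (f_1, f_2) \Num^+ (f_2) / \Num$, so the expression becomes
\begin{equation*}
\big( 1 + o (1) \big) \, \EE \big[ \rho_0 (x_1, x_1') \, \rho_{y_2} (x_2', x_2) \big].
\end{equation*}
By the Cauchy-Schwarz inequality and \eqref{moment}, this is at most $1 + o (1)$, which proves \eqref{twolines}.

Next consider \eqref{cramer}. For a good $Y$, the tilings with $Y_1 = Y$ contribute terms of total absolute value
\begin{equation}
\label{geometric}
\frac{\gamma^{x - x'} \Num^- (Y + x') \Num^+ (Y + x)}{\Num} = \big( 1 + o (1) \big) \sqrt{\PP [Y + x] \, \PP [Y + x']},
\end{equation}
by \eqref{lower} and \eqref{both}. The sum of \eqref{geometric} over good $Y$ is at most $1 + o (1)$. By Lemma \ref{mostflat}, the remaining tilings therefore contribute $o (1)$. This gives the first bound in \eqref{oneline}.

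The right side of \eqref{geometric} is symmetric in $x$ and $x'$. So, to prove the second statement in \eqref{oneline}, it suffices to compare signs. Let $x \ne x'$, and abbreviate $\bl = \bl (x, 0)$, $\bl' = \bl (x', 0)$, $\wh = \wh (x, 0)$, and $\wh' = \wh (x', 0)$. Let $\M$ and $\M'$ be any tilings of $D \setminus \{ \bl, \wh' \}$ and $D \setminus \{ \bl', \wh \}$, respectively, with the same set $Y_1$. We claim that
\begin{equation}
\label{signs}
\sgn \big( \M \cup \{ \bl \wh' \} \big) = \sgn \big( \M' \cup \{ \bl' \wh \} \big).
\end{equation}

Two bijections have the same sign if and only if the number of components of their union has the parity of the number of white faces. Exchange the parts of $\M$ and $\M'$ above the line, and insert the lozenges $\bl' \wh'$ and $\bl \wh$. This produces two tilings of $D$, which have the same sign. In their union, $\bl \wh$ and $\bl' \wh'$ are the only edges crossing the line that are not doubled. So these two edges lie on one cycle, which otherwise consists of a path from $\bl$ to $\bl'$ above the line and a path from $\wh$ to $\wh'$ below it. Replacing $\bl \wh$ and $\bl' \wh'$ with $\bl \wh'$ and $\bl' \wh$ again gives one cycle, and yields the union of the two bijections in \eqref{signs}. The number of components is unchanged, which proves the claim.

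For large $n$ and each good $Y$, \eqref{geometric} shows that the two families of tilings are either both empty or both nonempty. In the latter case, all of their members have a common sign by \eqref{signs}. Summing \eqref{geometric} with these signs gives $K_n (x, 0; x', 0) - K_n (x', 0; x, 0) = o (1)$.
\end{proof}

\section{The Ratio Estimate}
\label{RatioEstimate}

In this section we prove Proposition \ref{ratio}. In Section \ref{Walks} we recall a model of non-intersecting walks for which the analog of \eqref{ratioidentity} is an exact identity, with a function $\Delta$ that does not depend on the drift. In Section \ref{ProofRatio} we compare the tiling with this model.

\subsection{Non-Intersecting Walks on a Cycle}
\label{Walks}

Set $L = 4n$, $s_n = \lfloor sL \rfloor / L$, and $m = (1 - s_n) L$. A \emph{periodic row} is a function $g : \Z \to \Z$ with increments in $\{ 0, 1 \}$, such that $g (x + L) = g (x) + s_n L$. Its particles are the points $z_j = \max \{ x : x - g (x) \le j \}$ for $j \in \Z$, and they satisfy $z_{j + m} = z_j + L$. Define
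\begin{equation}
\label{delta}
\Delta (g) = \prod_{1 \le i < j \le m} \sin \frac{\pi (z_j - z_i)}{L} > 0.
\end{equation}

We say that a periodic row $\widetilde{g}$ \emph{follows} $g$ if placing $\widetilde{g}$ directly above $g$ gives a height function on $\Z \times \{ 0, 1 \}$. Equivalently, $\widetilde{g}$ is obtained by letting each particle either stay or jump one step to the right, periodically and without collisions. A jump from $z$ raises the height at $z + 1$ by one. The number of jumps per period is thus $|\widetilde{g} - g| = \sum_{x = 1}^L \big( \widetilde{g} (x) - g (x) \big)$.

By Vandermonde's formula, \eqref{delta} is a constant multiple of $\det [e^{\ii \theta_l z_j}]_{1 \le j, l \le m}$, where $\theta_l = \pi (2l - m - 1) / L$. This determinant vanishes if two particles collide. Its multilinearity therefore gives, for any $\beta > 0$,
\begin{equation}
\label{eigen}
\sum_{\widetilde{g} \text{ follows } g} \beta^{|\widetilde{g} - g|} \Delta (\widetilde{g}) = \lambda (\beta) \Delta (g), \qquad \text{where} \quad \lambda (\beta) = \prod_{l = 1}^m (1 + \beta e^{\ii \theta_l}).
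\end{equation}
Dividing the terms on the left by the right side defines the transition probabilities of a Markov chain. We run it from $g$ for $2n$ steps, and let $G (\cdot, y)$ be its state at time $y$. Its possible trajectories are the height functions $G$ on $\Z \times [0, 2n]$ with periodic rows and $G (\cdot, 0) = g$. If $G$ has top row $g_{\mathrm{top}}$, then its probability is
\begin{equation}
\label{trajectory}
\PP_g [G] = \lambda (\beta)^{-2n} \beta^{|g_{\mathrm{top}} - g|} \frac{\Delta (g_{\mathrm{top}})}{\Delta (g)}.
\end{equation}

For $\tau \in (0, 1 - s)$, set $\beta (\tau) = \sin (\pi \tau) / \sin \big( \pi (1 - s - \tau) \big)$, so that $\beta (t) = \gamma$. The next lemma states that $\tau$ is the speed of the chain with this parameter.

\begin{lem}
\label{drift}
Fix $\tau \in (0, 1 - s)$ and $\eta > 0$, and let $\beta = \beta (\tau)$. With probability $1 - o (1)$, uniformly in the initial row $g$, we have for all $x \in \Z$ and $0 \le y \le 2n$ that
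\begin{equation*}
\min_z \big( g (z) - s_n z \big) - \eta n \le G (x, y) - s_n x - \tau y \le \max_z \big( g (z) - s_n z \big) + \eta n.
\end{equation*}
\end{lem}

\begin{proof}
We first show that $\EE_g [G (x, y)]$ is nondecreasing in $g$. Holley's inequality \cite{AD,Hol} states that, if probability measures $\nu_1, \nu_2$ on a finite distributive lattice satisfy
\begin{equation}
\label{holley}
\nu_1 (u) \nu_2 (v) \le \nu_1 (u \wedge v) \nu_2 (u \vee v) \qquad \text{for all $u, v$},
\end{equation}
then $\nu_2$ stochastically dominates $\nu_1$. Let $\nu_1$ and $\nu_2$ be the laws after one step from $g_1 \le g_2$. If $u$ follows $g_1$ and $v$ follows $g_2$, then $u \wedge v$ follows $g_1$ and $u \vee v$ follows $g_2$, with the same total number of jumps. The particles $z_j$ of $u \wedge v$ and $u \vee v$ are the minima and maxima of those of $u$ and $v$. Since $\log \sin$ is concave on $(0, \pi)$, each factor of \eqref{delta} is log-supermodular in $(z_i, z_j)$. Hence $\Delta (u) \Delta (v) \le \Delta (u \wedge v) \Delta (u \vee v)$, which verifies \eqref{holley}. The monotonicity follows by induction on $y$.

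Next, differentiating \eqref{eigen} shows that the expected number of jumps per period in one step is $\beta \lambda' (\beta) / \lambda (\beta)$, from any row. Moreover,
\begin{equation*}
\frac{\beta \lambda' (\beta)}{L \lambda (\beta)} = \frac{1}{L} \sum_{l = 1}^m \frac{\beta e^{\ii \theta_l}}{1 + \beta e^{\ii \theta_l}} \longrightarrow \frac{1}{2 \pi} \int_{-\pi (1 - s)}^{\pi (1 - s)} \frac{\beta e^{\ii \theta} \, d \theta}{1 + \beta e^{\ii \theta}} = \frac{1}{\pi} \arg \big( 1 + \beta e^{\pi \ii (1 - s)} \big) = \tau,
\end{equation*}
where the last equality is the law of sines. Start the chain from the row $\lfloor s_n (x + X) \rfloor - \lfloor s_n X \rfloor$, where $X$ is uniform on $\{ 1, \ldots, L \}$. This row is within $1$ of $s_n x$, and its set of particles is translation-invariant in law. All sites then rise at the same expected rate, so $\EE [G (x, y)] = s_n x + \tau y + o (n)$, uniformly in $x$ and $y \le 2n$. Adding an integer to the initial row adds it to $G$. By monotonicity, for an arbitrary $g$ the asserted bounds thus hold for $\EE_g [G (x, y)]$, with $o (n)$ in place of $\eta n$.

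Finally, any two rows that follow the same row differ by at most $1$ at each site. So, again by monotonicity, the martingale obtained by conditioning $G (x, y)$ on successive rows has increments bounded by $1$. The Azuma-Hoeffding inequality shows that $G (x, y)$ deviates from its mean by more than $\eta n / 2$ with probability at most $2 e^{-\eta^2 n / 16}$. A union bound over the $O (n^2)$ vertices in one period completes the proof.
\end{proof}

We also need to know that a ratio of values of $\Delta$ is insensitive to distant perturbations.

\begin{lem}
\label{distant}
Fix $z \in \Z$, and let $f, g$ be periodic rows that agree on $[-n / 4, n / 4]$, with a particle at $z$ and a hole at $z + 1$. Let $f', g'$ be obtained by moving this particle (and its translates by $L \Z$) one step to the right. Then, for large $n$,
\begin{equation*}
\log \frac{\Delta (f')}{\Delta (f)} - \log \frac{\Delta (g')}{\Delta (g)} = O \big( n^{-1} \max |g - f| \big).
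\end{equation*}
\end{lem}

\begin{proof}
Set $u = g - f$ and $\chi (x) = \log \sin \big( \pi (x - z - 1) / L \big) - \log \sin \big( \pi (x - z) / L \big)$. By \eqref{delta}, the left side is the sum of $\chi (x) \big( u (x + 1) - u (x) \big)$ over $n / 8 \le x \le L - n / 8$. The function $u$ vanishes near both ends of this range, on which $\chi (x) - \chi (x - 1) = O (n^{-2})$. Summation by parts gives the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{ratio}}
\label{ProofRatio}

We extend each flat row $f$ to a periodic row, also denoted by $f$. On the translates of $J$ by $L \Z$, the extension is determined by $f (x + L) = f (x) + s_n L$. On the gaps between them, which have length $2n + o (n)$, we interpolate linearly and take integer parts. The slope of this interpolation is $s + o (1) \in (0, 1)$, so we obtain a periodic row, with $f (x) = s_n x + o (n)$ uniformly in $x$ and $f$. The values on the gaps are the same for all $f$. We define $\Delta (f)$ by \eqref{delta}.

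\begin{proof}[Proof of Proposition \ref{ratio}]
The function $\Delta$ does not depend on $t$. So the reflection from Section \ref{Symmetries} preserves $\Delta$ and exchanges $Z^+$ with $Z^-$, and it suffices to treat $Z^+$.

Each of $f$ and $f'$ is reached from $f \wedge f'$ by a bounded number of jumps of single particles, if we always move the rightmost particle that is not yet in place. All of the intermediate rows are flat. We may therefore assume that $f'$ is obtained from $f$ by moving a particle from a fixed site $z$ to $z + 1$, which raises the height at the vertex $v_0 = (z + 1, 0)$. For any periodic row $g$ that agrees with $f$ near $z$, let $g'$ be the result of the same move, made periodically. We must show that
\begin{equation}
\label{goal}
\Num^+ (f') = \big( 1 + o (1) \big) \gamma \, \frac{\Delta (f')}{\Delta (f)} \, \Num^+ (f).
\end{equation}

\emph{Step 1: Two barriers.} Fix $0 < \varepsilon < \frac{1}{2} \min_i p_i$. Set $\kappa (x) = \varepsilon \big( \dist (x, L \Z) - n / 2 \big)$ and
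\begin{equation*}
g_+ (x) = \max \big\{ f (x), \lfloor s_n x + \kappa (x) \rfloor \big\}; \qquad g_- (x) = \min \big\{ f (x), \lfloor s_n x - \kappa (x) \rfloor \big\}.
\end{equation*}
For large $n$, these are periodic rows that agree with $f$ on $[-n / 4, n / 4]$ and satisfy $|g_{\pm} - f| \le 2 \varepsilon n$. Set $\beta_{\pm} = \beta (t \pm \varepsilon)$. By Lemma \ref{distant},
\begin{equation}
\label{compare}
\beta_{\pm} \frac{\Delta (g_{\pm}')}{\Delta (g_{\pm})} = e^{O (\varepsilon)} \gamma \, \frac{\Delta (f')}{\Delta (f)}.
\end{equation}

Let $G_+$ be the chain with parameter $\beta_+$ started from $g_+$, and let $G_-$ be the chain with parameter $\beta_-$ started from $g_-'$. Set $\Gamma = \partial \Lambda \cap \{ y \ge 0 \}$. We claim that, uniformly in $f$,
\begin{equation}
\label{barrier}
\PP [G_+ \ge h \text{ on } \Gamma] = 1 - o (1); \qquad \PP [G_- \le h \text{ on } \Gamma] = 1 - o (1).
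\end{equation}
Each vertex $(x, y) \in \Gamma$ satisfies $\max \{ |x|, y \} \le n + o (n)$ and $|x| + y \ge n - o (n)$. Also, $h (x, y) = s_n x + ty + o (n)$ by \eqref{mean}. At the vertices with $y \ge \varepsilon n / 4$, both inequalities follow from Lemma \ref{drift} with $\eta = \varepsilon^2 / 8$, since there $\varepsilon y \ge 2 \eta n$. At the other vertices we have $|x| \ge 7n / 8 - o (n)$, and so $\kappa (x) \ge 3 \varepsilon n / 8 - o (n)$. There, both inequalities hold deterministically for large $n$, because $0 \le y < \varepsilon n / 4$ and
\begin{equation*}
G_+ (x, y) \ge g_+ (x) \ge s_n x + \kappa (x) - 1; \qquad G_- (x, y) \le g_- (x) + y \le s_n x - \kappa (x) + y.
\end{equation*}
This proves \eqref{barrier}.

\emph{Step 2: Swapping a cluster.} Let $F$ be a height function counted by $\Num^+ (f')$, and let $G$ be a trajectory from $g_+$ with $G \ge h$ on $\Gamma$. Then $F \le G$ at every boundary vertex of $\Lambda^+$ other than $v_0$, while $F (v_0) = G (v_0) + 1$. Let $W$ be the connected component of $v_0$ in the set of vertices of $\Lambda^+$ where $F > G$. It contains no other boundary vertex of $\Lambda^+$.

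Define $F^*$ and $G^*$ by exchanging the values of $F$ and $G$ on $W$, and repeating the change to $G$ periodically. This makes sense because the translates of $\Lambda^+$ by multiples of $(L, 0)$ are disjoint. The difference $F - G$ changes by at most $1$ along an edge, so $F = G$ at every vertex of $\Lambda^+ \setminus W$ adjacent to $W$. Hence $F^*$ and $G^*$ are height functions. The function $F^*$ is counted by $\Num^+ (f)$, and $G^*$ is a trajectory from $g_+'$ with the same top row as $G$. By \eqref{trajectory},
\begin{equation*}
\PP_{g_+} [G] = \beta_+ \frac{\Delta (g_+')}{\Delta (g_+)} \, \PP_{g_+'} [G^*].
\end{equation*}
The map $(F, G) \mapsto (F^*, G^*)$ is injective, since $W$ is the component of $v_0$ in $\{ F^* < G^* \}$. Summing over $(F, G)$, we obtain
\begin{equation}
\label{above}
\PP [G_+ \ge h \text{ on } \Gamma] \cdot \Num^+ (f') \le \beta_+ \frac{\Delta (g_+')}{\Delta (g_+)} \, \Num^+ (f).
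\end{equation}

For the opposite bound, let $F$ be counted by $\Num^+ (f)$, and let $G$ be a trajectory from $g_-'$ with $G \le h$ on $\Gamma$. Now $v_0$ is the only boundary vertex of $\Lambda^+$ where $G > F$. Exchanging $F$ and $G$ on its component in $\{ G > F \}$ gives, injectively, a function counted by $\Num^+ (f')$ and a trajectory from $g_-$. Hence
\begin{equation}
\label{below}
\PP [G_- \le h \text{ on } \Gamma] \cdot \beta_- \frac{\Delta (g_-')}{\Delta (g_-)} \, \Num^+ (f) \le \Num^+ (f').
\end{equation}
Inserting \eqref{compare} and \eqref{barrier} into \eqref{above} and \eqref{below}, and letting first $n \to \infty$ and then $\varepsilon \to 0$, we obtain \eqref{goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agg} A. Aggarwal, Universality for lozenge tiling local statistics, \emph{Ann. of Math.} \textbf{198} (2023), 881--1012. arXiv:1907.09991.

\bibitem{AD} R. Ahlswede and D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, \emph{Z. Wahrsch. Verw. Gebiete} \textbf{43} (1978), 183--185.

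\bibitem{AM} H. Araki and T. Matsui, Ground states of the $XY$-model, \emph{Comm. Math. Phys.} \textbf{101} (1985), 213--245.

\bibitem{BKMM} J. Baik, T. Kriecherbauer, K. T.-R. McLaughlin, and P. D. Miller, \emph{Discrete Orthogonal Polynomials: Asymptotics and Applications}, Ann. of Math. Stud. \textbf{164}, Princeton University Press, 2007.

\bibitem{BT} A. Ben-Hamou and P. Tarrago, Universality of cutoff for independent random walks on the circle conditioned not to intersect, preprint, arXiv:2512.24307.

\bibitem{BBG} T. Berggren, A. Borodin, and T. George, Dimer models on astroidal zig-zag graphs, preprint, arXiv:2605.03896.

\bibitem{CEP} H. Cohn, N. Elkies, and J. Propp, Local statistics for random domino tilings of the Aztec diamond, \emph{Duke Math. J.} \textbf{85} (1996), 117--166.

\bibitem{CKP} H. Cohn, R. Kenyon, and J. Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} \textbf{14} (2001), 297--346.

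\bibitem{DS} D. De Silva and O. Savin, Minimizers of convex functionals arising in random surfaces, \emph{Duke Math. J.} \textbf{151} (2010), 487--532.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb, and B. Simon, Phase transitions and reflection positivity. I, \emph{Comm. Math. Phys.} \textbf{62} (1978), 1--34.

\bibitem{Gor08} V. Gorin, Nonintersecting paths and the Hahn orthogonal polynomial ensemble, \emph{Funct. Anal. Appl.} \textbf{42} (2008), 180--197.

\bibitem{Gor17} V. Gorin, Bulk universality for random lozenge tilings near straight boundaries and for tensor products, \emph{Comm. Math. Phys.} \textbf{354} (2017), 317--344.

\bibitem{Gor21} V. Gorin, \emph{Lectures on Random Lozenge Tilings}, Cambridge University Press, 2021.

\bibitem{GP} V. Gorin and L. Petrov, Universality of local statistics for noncolliding random walks, \emph{Ann. Probab.} \textbf{47} (2019), 2686--2753.

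\bibitem{Hol} R. Holley, Remarks on the FKG inequalities, \emph{Comm. Math. Phys.} \textbf{36} (1974), 227--231.

\bibitem{Hua} J. Huang, Height fluctuation for lozenge tilings of polygons, preprint, arXiv:2609.04789.

\bibitem{Kas} P. W. Kasteleyn, The statistics of dimers on a lattice. I, \emph{Physica} \textbf{27} (1961), 1209--1225.

\bibitem{Ken97} R. Kenyon, Local statistics of lattice dimers, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{33} (1997), 591--618.

\bibitem{Ken09} R. Kenyon, Lectures on dimers, in \emph{Statistical Mechanics}, IAS/Park City Math. Ser. \textbf{16}, Amer. Math. Soc., 2009, 191--230.

\bibitem{KOS} R. Kenyon, A. Okounkov, and S. Sheffield, Dimers and amoebae, \emph{Ann. of Math.} \textbf{163} (2006), 1019--1056.

\bibitem{KOR} W. K\"onig, N. O'Connell, and S. Roch, Non-colliding random walks, tandem queues, and discrete orthogonal polynomial ensembles, \emph{Electron. J. Probab.} \textbf{7} (2002), no. 5.

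\bibitem{Las} B. Laslier, Local limits of lozenge tilings are stable under bounded boundary height perturbations, \emph{Probab. Theory Related Fields} \textbf{173} (2019), 1243--1264.

\bibitem{MOW} A. P. Metcalfe, N. O'Connell, and J. Warren, Interlaced processes on the circle, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{45} (2009), 1165--1184.

\bibitem{OR} A. Okounkov and N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, \emph{J. Amer. Math. Soc.} \textbf{16} (2003), 581--603.

\bibitem{Pet} L. Petrov, Asymptotics of random lozenge tilings via Gelfand-Tsetlin schemes, \emph{Probab. Theory Related Fields} \textbf{160} (2014), 429--487.

\bibitem{She} S. Sheffield, \emph{Random Surfaces}, Ast\'erisque \textbf{304} (2005).

\end{thebibliography}

\end{document}
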